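\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsthm,amssymb,amsfonts,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\vol}{\operatorname{vol}}

\title[The entropic isoperimetric problem in symmetric spaces]{The entropic isoperimetric problem in symmetric spaces of non-compact type}
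\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that in every symmetric space $M$ of non-compact type, of any rank, the probability density with given entropy and least Fisher information is unique up to isometries, log-concave, and invariant under the isotropy group of a point. The same holds for the extremals of the sharp logarithmic Sobolev inequalities of $M$. The proof uses no rearrangement. As an application, we show that the volume of an isoperimetric set in $M\times H_{\C}^m$ is distributed over $M$ according to one of these invariant densities, in the limit $m\to\infty$ and at every exponential scale of volumes.
\end{abstract}
\maketitle

\section{Introduction}
Let $M=G/K$ be a symmetric space of non-compact type and dimension $n$, where $G$ is the identity component of the isometry group and $K$ is the isotropy group of a base point $o$. The rank is arbitrary. For a function $f\geq0$ with $\sqrt f\in H^1(M)$, the entropy and the Fisher information are
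\[
S(f):=-\int_M f\log f,\qquad I(f):=4\int_M|\nabla\sqrt f|^2=\int_M\frac{|\nabla f|^2}{f}.
\]
If $f$ is a probability density, $e^{S(f)}$ plays the role of the volume of a set, and $\sqrt{I(f)}$ that of the ratio between perimeter and volume. For $s\in\R$, the \emph{entropic isoperimetric problem} is
\begin{equation}\label{eq:problem}
\inf\Bigl\{I(f):\ \int_M f=1,\ S(f)=s\Bigr\}.
\end{equation}
Our main result, proved in Section \ref{sec:proof}, describes all its solutions.

\begin{theorem}\label{thm:main}
In every symmetric space of non-compact type, and for every $s\in\R$, Problem \eqref{eq:problem} has a solution $f$, which is unique up to the action of $G$. It is positive, real-analytic and invariant under the isotropy group of a point, and $\log f$ is concave along geodesics.
\end{theorem}

In $\R^n$ the solutions are the Gaussians. This is the inequality of A.~J.~Stam \cite{Stam}, equivalent to the logarithmic Sobolev inequality of L.~Gross \cite{Gross}. The equality cases are due to E.~A.~Carlen \cite{Carlen}, and the analogy with isoperimetry was developed by M.~Costa and T.~Cover \cite{CostaCover}.

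Our motivation is the isoperimetric problem for sets. In rank one, the Gromov--Ros conjecture asserts that its solutions are geodesic balls. L.~Silini \cite{Silini} proved this among Hopf-symmetric sets, by means of a log-convex density on the real hyperbolic space, and D.~Kalaj \cite{Kalaj} recently obtained it in general. In higher rank geodesic spheres do not have constant mean curvature, and there is no explicit candidate. The natural question, which goes back to the work of W.-Y.~Hsiang \cite{Hsiang}, is whether minimizers are invariant under the isotropy group of a point. Products of real hyperbolic spaces can be treated by reflections, see W.-T.~Hsiang and W.-Y.~Hsiang \cite{HH}. An irreducible space of higher rank has no reflections in hypersurfaces, the orbits of $K$ have codimension at least two, and no rearrangement inequality is known. Theorem \ref{thm:main} answers the entropic form of the question in all spaces, and gives uniqueness as well.

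We work with the Lagrangian form of \eqref{eq:problem}. For $\kappa>0$ set
\[
\F_\kappa(f):=\tfrac14I(f)+\kappa S(f),\qquad \Lambda(\kappa):=\inf\Bigl\{\F_\kappa(f):\int_Mf=1\Bigr\}.
\]
Up to a positive factor and an additive constant, $\F_\kappa$ is G.~Perelman's $\mathcal W$-functional \cite{Perelman} at the scale $\tau=1/(4\kappa)$. By homogeneity, $\Lambda(\kappa)$ is the best constant in the logarithmic Sobolev inequality
\begin{equation}\label{eq:LSI}
\int_M|\nabla v|^2-\kappa\int_Mv^2\log v^2\geq\Lambda(\kappa)\mu-\kappa\mu\log\mu,\qquad\mu:=\int_Mv^2.
\end{equation}

\begin{definition}\label{def:stable}
A \emph{solution} is a function $u\in H^1(M)$ with $u\geq0$ and $\int_Mu^2=1$ which satisfies, for some $\lambda\in\R$ and in the sense of distributions,
\begin{equation}\label{eq:EL}
\Delta u+\kappa u\log u^2+\lambda u=0.
\end{equation}
It is \emph{stable} if for all $\phi\in C_c^\infty(M)$
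\begin{equation}\label{eq:stable}
\int_Mu^2|\nabla\phi|^2\geq2\kappa\Bigl(\int_Mu^2\phi^2-\Bigl(\int_Mu^2\phi\Bigr)^2\Bigr).
\end{equation}
\end{definition}

\begin{theorem}\label{thm:stable}
For every $\kappa>0$ there is a positive, real-analytic, $K$-invariant and log-concave probability density $f_\kappa$ such that the following are equivalent for a probability density $f$:
\begin{enumerate}[i.]
\item $f$ minimizes $\F_\kappa$;
\item $\sqrt f$ is a stable solution;
\item $f=f_\kappa\circ g$ for some $g\in G$.
\end{enumerate}
\end{theorem}

The proof chooses a center of mass and sums the second variation over $n$ test functions. This scheme comes from J.~Hersch \cite{Hersch}, and was used by R.~L.~Frank and E.~H.~Lieb \cite{FrankLieb} and in \cite{Kalaj}. In these works the optimizer is explicit, and the sign of the sum is found by a computation. Our optimizer is not explicit. The new point is Lemma \ref{lem:trace}, which shows that the sign only depends on the \emph{log-concavity} of one invariant solution. It may be seen as a nonlinear relative of a lemma of B.~Klartag \cite{Klartag} on first eigenfunctions of convex domains.

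The densities $f_\kappa$ also govern an isoperimetric problem for sets. Let $H_\C^m$ be the complex hyperbolic space with curvature in $[-4,-1]$, and let $P$ and $V$ be the perimeter and the volume in the symmetric space $M\times H_\C^m$. For a set $E$ and $x\in M$, put $E_x:=\{y:(x,y)\in E\}$ and $f_E(x):=\vol(E_x)/V(E)$. In Section \ref{sec:sets} we prove the following.

\begin{theorem}\label{thm:sets}
Let $E_m\subset M\times H_\C^m$ be isoperimetric sets with $V(E_m)^{1/m}\to\pi e/\kappa$ for some $\kappa>0$. Then there are $g_m\in G$ such that $f_{E_m}\circ g_m\to f_\kappa$ in $L^1(M)$. Moreover, writing $V(E_m)=(\pi m/\kappa_m)^m/m!$, we have
\[
\Bigl(\frac{P(E_m)}{V(E_m)}\Bigr)^2=4m^2+4m\kappa_m+4\Lambda(\kappa)+o(1),
\]
and the same expansion is attained by $K\times U(m)$-invariant sets.
\end{theorem}

\begin{remark}
We do not prove that the isoperimetric sets of a fixed space of higher rank are $K$-invariant. Lemma \ref{lem:trace} uses the precise form of \eqref{eq:EL}, and for sets we only obtain the asymptotic statement above.
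\end{remark}

\section{Preliminaries}
We write $r:=d(o,\cdot)$. Integrals without a domain are taken over $M$.

\subsection{Invariant functions}
We refer to \cite{Helgason} for the structure theory. Let $\mathfrak g=\mathfrak k\oplus\fp$ be the Cartan decomposition, with $\fp=T_oM$, and let $\fa\subset\fp$ be a maximal abelian subspace. We regard each root $\alpha$ as a vector of $\fa$, so that $\alpha(x)=\langle\alpha,x\rangle$, and call $m_\alpha$ its multiplicity. The reflections $s_\alpha$ in the walls $\{\alpha=0\}$ generate the Weyl group $W$. A $K$-invariant function $v$ on $M$ corresponds to the $W$-invariant function $v(x):=v(\exp(x)o)$ on $\fa$. We denote Euclidean derivatives on $\fa$ by $D$.

Let $v$ be smooth and $K$-invariant, and identify $T_{\exp(x)o}M$ with $\fp$ by parallel transport. Then $\nabla v=Dv(x)$. The Hessian $\nabla^2v$ preserves $\fa$, where it equals $D^2v(x)$, and on $\fa^\perp$ it has the eigenvalues
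\[
\Gamma_\alpha v(x):=
\begin{cases}
\coth(\alpha(x))\,\alpha(Dv(x))&\text{if }\alpha(x)\neq0,\\
D^2v(x)(\alpha,\alpha)/|\alpha|^2&\text{if }\alpha(x)=0,
\end{cases}
\]
with multiplicity $m_\alpha$, for $\alpha>0$. The first line comes from the metric in polar coordinates. The second follows by continuity, because $\alpha(Dv)=0$ on $\{\alpha=0\}$. In particular
\begin{equation}\label{eq:laplacian}
\Delta v=\operatorname{tr}D^2v+\sum_{\alpha>0}m_\alpha\Gamma_\alpha v.
\end{equation}
Let $X_1,\dots,X_n$ be the Killing fields generated by an orthonormal basis $e_1,\dots,e_n$ of $\fp$. They grow at most exponentially in $r$, and so do their covariant derivatives.

\begin{lemma}\label{lem:invariant}
Let $v$ be smooth and $K$-invariant. Then $\sum_i(X_iv)^2=|\nabla v|^2$. If $v$ is concave on $\fa$, then $\nabla^2v\leq0$ on $M$.
\end{lemma}
\begin{proof}
At $\exp(x)o$ the Jacobi equation gives $X_i=\cosh(\operatorname{ad}x)e_i$. The operator $\cosh(\operatorname{ad}x)$ is symmetric and is the identity on $\fa$, so $X_iv=\langle e_i,Dv(x)\rangle$. This proves the identity on $\exp(\fa)o$, and both sides are $K$-invariant. If $v$ is concave on $\fa$, its invariance under $s_\alpha$ gives $\alpha(x)\alpha(Dv(x))\leq0$. Hence $\Gamma_\alpha v\leq0$ for every $\alpha$.
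\end{proof}

\subsection{Compactness}
We need a form of the concentration-compactness principle of P.-L.~Lions \cite{Lions} which also covers the sets of Theorem \ref{thm:sets}. Let $\TV(f)$ be the total variation of $f$, and $L(f):=\int f|\log f|$. For a probability density we have $\TV(f)\leq\sqrt{I(f)}$. We will use the dual formula
\begin{equation}\label{eq:dual}
\tfrac14I(f)=\sup_Z\int f\bigl(\tfrac12\dv Z-\tfrac14|Z|^2\bigr),
\end{equation}
where $Z$ ranges over smooth vector fields with compact support. For $0\leq f\in L^1(M)$, the supremum is finite exactly when $\sqrt f\in H^1(M)$.

Partition $M$ into the Voronoi cells $Q$ of a maximal $1$-separated set. Each cell lies in a unit ball, and these balls have bounded overlap. By H\"older's inequality, $\int_Qf^{1+1/n}\leq(\int_Qf)^{1/n}\|f\|_{L^{n/(n-1)}(Q)}$. The Sobolev inequality on unit balls then gives, for a probability density $f$ and any union of cells $T$,
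\begin{equation}\label{eq:cells}
\int_Tf^{1+1/n}\leq C\Bigl(\max_{Q\subset T}\int_Qf\Bigr)^{1/n}\bigl(1+\TV(f)\bigr).
\end{equation}
Since $\log_+f\leq n\log(1+f^{1/n})$, Jensen's inequality yields $\int f\log_+f\leq C\log(2+\TV(f))$, that is
\begin{equation}\label{eq:entropy_bound}
S(f)\geq L(f)-C\log(2+\TV(f)).
\end{equation}
In particular $\Lambda(\kappa)$ is finite, and $I$ and $L$ are bounded on the sublevel sets of $\F_\kappa$.

\begin{lemma}\label{lem:profiles}
Let $f_j$ be probability densities with $\TV(f_j)+L(f_j)$ bounded. Along a subsequence, there is a finite or countable family of sequences $(g_j^i)_j$ in $G$ such that $d(g_j^io,g_j^{i'}o)\to\infty$ for $i\neq i'$, $f_j\circ g_j^i\to f^i$ in $L^1_{\rm loc}$, and
\[
\sum_i\int f^i=1,\qquad\sum_iL(f^i)<\infty,\qquad\liminf_jS(f_j)\geq\sum_iS(f^i).
\]
\end{lemma}
\begin{proof}
Order the cells by decreasing $f_j$-mass, and let $T_{j,l}$ be the complement of the first $l$ of them. By \eqref{eq:cells}, $\int_{T_{j,l}}f_j^{1+1/n}\leq Cl^{-1/n}$. Separating the sets $\{f_j>\delta\}$ and $\{f_j\leq\delta\}$ for $\delta\in(0,1)$, we get
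\[
\int_{T_{j,l}}f_j\leq C(\delta l)^{-1/n}+\frac{L(f_j)}{|\log\delta|}.
\]
Hence the integrals of $f_j$ and of $f_j\log_+f_j$ over $T_{j,l}$ tend to zero as $l\to\infty$, uniformly in $j$.

By a diagonal argument, we may assume that for each pair of indices the distance between the corresponding cells either stays bounded or tends to infinity. The first alternative is an equivalence relation. Choose one index $i$ in each class, and let $g_j^i$ send $o$ into the $i$-th cell. By compactness in $BV$, we may assume that $f_j\circ g_j^i\to f^i$ in $L^{1+1/n}_{\rm loc}$. Thus the integrals of $f_j$, $f_j\log f_j$ and $f_j|\log f_j|$ over $B(g_j^io,R)$ converge for every $R$. Any finite collection of these balls is eventually disjoint. Moreover, for each $l$, finitely many of them with a fixed radius cover $M\setminus T_{j,l}$. The three claims follow.
\end{proof}

\begin{lemma}\label{lem:compactness}
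Let $f_j$ be probability densities with $\TV(f_j)$ and $L(f_j)$ finite, and let $N_j$ be real numbers with $\limsup N_j\leq\Lambda(\kappa)$. Suppose that for every $\beta>0$ there is a sequence $\eps_j\to0$ such that, for $j$ large,
\begin{equation}\label{eq:almost}
N_j\geq\int f_j\bigl(\tfrac12\dv Z-\tfrac14|Z|^2\bigr)+\kappa S(f_j)-\eps_j\bigl(1+L(f_j)\bigr)
\end{equation}
for all smooth, compactly supported $Z$ with $|Z|\leq\beta$. Then $N_j\to\Lambda(\kappa)$. Along a subsequence, suitable translates $f_j\circ g_j$ converge in $L^1(M)$ to a minimizer $f$ of $\F_\kappa$, and $S(f_j)\to S(f)$.
\end{lemma}
\begin{proof}
Taking the supremum over $|Z|\leq1$ and using \eqref{eq:entropy_bound}, we see that $\TV(f_j)+L(f_j)$ is bounded. Apply Lemma \ref{lem:profiles}. Choose finitely many compactly supported fields $Z^i$, and insert the sum of their push-forwards $(g_j^i)_*Z^i$ in \eqref{eq:almost}. By \eqref{eq:dual},
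\begin{equation}\label{eq:liminf}
\liminf_j\bigl(N_j-\kappa S(f_j)\bigr)\geq\sum_i\tfrac14I(f^i).
\end{equation}
Setting $\mu_i:=\int f^i$ and using \eqref{eq:LSI}, we obtain
\[
\Lambda(\kappa)\geq\liminf_jN_j\geq\sum_i\F_\kappa(f^i)\geq\Lambda(\kappa)-\kappa\sum_i\mu_i\log\mu_i.
\]
Since $\sum_i\mu_i=1$, one $\mu_i$ equals $1$ and the others vanish. The corresponding $f:=f^i$ is a minimizer, and the convergence holds in $L^1(M)$ because no mass is lost. The argument applies to every subsequence, so $N_j\to\Lambda(\kappa)$. Now \eqref{eq:liminf} gives $\limsup S(f_j)\leq S(f)$, and the opposite inequality is part of Lemma \ref{lem:profiles}.
\end{proof}

By \eqref{eq:dual}, the lemma applies to any minimizing sequence, with $N_j=\F_\kappa(f_j)$ and $\eps_j=0$. Thus $\F_\kappa$ has a minimizer.

\subsection{Qualitative properties of the minimizers}
\begin{lemma}\label{lem:regularity}
Every solution $u$ is positive and real-analytic, and $u+|\nabla u|+|\Delta u|=O(e^{-\beta r})$ for every $\beta>0$. If $f$ minimizes $\F_\kappa$, then $\sqrt f$ is a stable solution.
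\end{lemma}
\begin{proof}
We have $-\Delta u\leq(\kappa\log_+u^2+|\lambda|)u$, and the coefficient is bounded in $L^q$ on unit balls for every $q<\infty$. The local estimate for subsolutions gives $u(p)\leq C\|u\|_{L^2(B(p,1))}$, so $u$ is bounded and tends to zero at infinity. Elliptic regularity gives $u\in C^2$. The strong maximum principle of J.~L.~V\'azquez \cite{Vazquez} applies to $\Delta u\leq b(u)$ when $b$ is increasing near zero, $b(0)=0$ and $\int_0(tb(t))^{-1/2}dt=\infty$. With $b(t)=Ct|\log t|$, it shows that $u>0$. Hence \eqref{eq:EL} is an analytic elliptic equation, and $u$ is analytic.

Outside a large ball we have $\Delta u\geq\beta^2u$, while $\Delta e^{-\beta r}\leq\beta^2e^{-\beta r}$ because $\Delta r\geq0$. The maximum principle gives $u\leq Ce^{-\beta r}$. The equation and the interior gradient estimate give the decay of $\Delta u$ and $\nabla u$.

If $f=u^2$ is a minimizer, then $u$ gives equality in \eqref{eq:LSI}. Compactly supported variations yield \eqref{eq:EL} with $\lambda=\Lambda(\kappa)$. Take $v=uh$ with $h=1+t\phi$. Using the equation, \eqref{eq:LSI} becomes
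\[
\int u^2|\nabla h|^2\geq\kappa\Bigl(\int u^2h^2\log h^2-\mu\log\mu\Bigr),\qquad\mu=\int u^2h^2.
\]
The terms of order $t^2$ give \eqref{eq:stable}.
\end{proof}

If $u=e^\varphi$ is a solution, then
\begin{equation}\label{eq:log}
\Delta\varphi+|\nabla\varphi|^2+2\kappa\varphi=\text{constant}.
\end{equation}
By the decay of $u$, we may integrate by parts against functions of at most exponential growth. For the same reason, \eqref{eq:stable} extends to every smooth $\phi$ such that $\phi$ and $\nabla\phi$ grow at most exponentially.

\section{The proof}\label{sec:proof}
We compare an arbitrary stable solution with one invariant solution, the model. We do not need to know in advance that the model is stable. It is constructed in Section \ref{sec:model}.

\begin{lemma}[The model lemma]\label{lem:model}
For every $\kappa>0$ there is a $K$-invariant solution $U=e^\psi$ such that $\nabla^2\psi\leq0$ on $M$, $\nabla^2\psi$ is negative definite at $o$, and
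\[
|\psi|+|\nabla\psi|+|\nabla^2\psi|\leq C(1+r)^4.
\]
\end{lemma}

Our test functions are the derivatives $\phi_i:=X_i\psi$ of the model along the Killing fields.

\begin{lemma}[The trace identity]\label{lem:trace}
Let $u=e^\varphi$ be any solution with the same $\kappa$, and put $\chi:=\varphi-\psi$. Then
\[
\sum_{i=1}^n\int u^2\bigl(|\nabla\phi_i|^2-2\kappa\phi_i^2\bigr)=2\int u^2\,\nabla^2\psi(\nabla\chi,\nabla\chi).
\]
\end{lemma}
\begin{proof}
Since $X_i$ is a Killing field, differentiating \eqref{eq:log} for $\psi$ gives
\[
\Delta\phi_i+2\langle\nabla\psi,\nabla\phi_i\rangle+2\kappa\phi_i=0.
\]
Multiplying by $u^2\phi_i$ and integrating by parts, we get
\[
\int u^2\bigl(|\nabla\phi_i|^2-2\kappa\phi_i^2\bigr)=-\int u^2\langle\nabla\chi,\nabla(\phi_i^2)\rangle.
\]
By Lemma \ref{lem:invariant} we have $\sum_i\phi_i^2=|\nabla\psi|^2$. Therefore
\begin{equation}\label{eq:first}
\sum_i\int u^2\bigl(|\nabla\phi_i|^2-2\kappa\phi_i^2\bigr)=-2\int u^2\,\nabla^2\psi(\nabla\chi,\nabla\psi).
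\end{equation}

Next, consider the symmetric tensor
\[
\mathcal T:=du\otimes du-\tfrac14\bigl(\Delta(u^2)+2\kappa u^2\bigr)\langle\cdot,\cdot\rangle.
\]
Using $\Delta(u^2)=2|\nabla u|^2+2u\Delta u$ and $\Delta u/u=-2\kappa\varphi-\lambda$, we find
\[
\dv\mathcal T=\tfrac12\bigl(\Delta u\,\nabla u-u\nabla\Delta u\bigr)-\kappa u\nabla u=-\tfrac12u^2\,\nabla\Bigl(\frac{\Delta u}{u}+2\kappa\varphi\Bigr)=0.
\]
Hence $\int\langle\mathcal T,\nabla^2\psi\rangle=0$. Integrating by parts once more and using \eqref{eq:log} for $\psi$, we obtain
\begin{align*}
\int\nabla^2\psi(\nabla u,\nabla u)&=\tfrac14\int\bigl(\Delta(u^2)+2\kappa u^2\bigr)\Delta\psi
=-\tfrac14\int\bigl\langle\nabla(u^2),\nabla(\Delta\psi+2\kappa\psi)\bigr\rangle\\
&=\tfrac14\int\bigl\langle\nabla(u^2),\nabla|\nabla\psi|^2\bigr\rangle=\int u\,\nabla^2\psi(\nabla u,\nabla\psi).
\end{align*}
Since $\nabla u=u\nabla\varphi$, this says that $\int u^2\,\nabla^2\psi(\nabla\chi,\nabla\varphi)=0$. We conclude by adding twice this integral to the right-hand side of \eqref{eq:first}.
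\end{proof}

With these two lemmas we can prove the main results.

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Set $f_\kappa:=U^2$. By Lemma \ref{lem:regularity}, i.\ implies ii.

Let $u$ be a stable solution. Since $\psi$ is $K$-invariant, the continuous function $g\mapsto\int u^2\,\psi\circ g^{-1}$ only depends on the point $go$. It tends to $-\infty$ when $go$ leaves every compact set, because $\psi$ is bounded above and tends to $-\infty$. So it has a maximum. Replacing $u$ by a translate, we may assume that the maximum is attained at the identity. Differentiating there gives
\[
\int u^2\phi_i=0,\qquad i=1,\dots,n.
\]
By stability and Lemma \ref{lem:trace},
\[
\int u^2\,\nabla^2\psi(\nabla\chi,\nabla\chi)\geq0.
\]
But $\nabla^2\psi\leq0$ everywhere, and $\nabla^2\psi$ is negative definite near $o$. Hence $\chi$ is constant near $o$, and then on $M$ by analyticity. As $u$ and $U$ have the same $L^2$ norm, $u=U$. Thus ii.\ implies iii.

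Finally, a minimizer exists, and we have just shown that it is a translate of $f_\kappa$. Since $\F_\kappa$ is $G$-invariant, iii.\ implies i.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $s(\kappa):=S(f_\kappa)$. If $s=s(\kappa)$, the solutions of \eqref{eq:problem} are exactly the minimizers of $\F_\kappa$. So it suffices to show that $s(\kappa)$ takes every real value.

Adding the minimality inequalities for $f_\kappa$ and $f_{\kappa'}$ gives $(\kappa'-\kappa)(s(\kappa')-s(\kappa))\leq0$. Thus $s(\kappa)$ is non-increasing, and hence locally bounded. If $\kappa_j\to\kappa>0$, it follows that $f_{\kappa_j}$ is a minimizing sequence for $\F_\kappa$. Lemma \ref{lem:compactness} and Theorem \ref{thm:stable} then give $s(\kappa_j)\to s(\kappa)$. So $s(\kappa)$ is continuous.

For every probability density $f$ with $\sqrt f\in C_c^\infty(M)$ we have
\begin{equation}\label{eq:comparison}
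\tfrac14I(f_\kappa)+\kappa s(\kappa)\leq\tfrac14I(f)+\kappa S(f).
\end{equation}
Since $S(f)$ can be arbitrarily negative, $s(\kappa)\to-\infty$ as $\kappa\to\infty$.

Suppose that $s(\kappa)$ stays bounded as $\kappa\to0$. Then \eqref{eq:comparison} shows that $\frac14I(f_\kappa)$ tends to the bottom $\lambda_0$ of the spectrum of $-\Delta$. By \eqref{eq:entropy_bound} and Lemma \ref{lem:profiles}, a sequence of translates of $\sqrt{f_\kappa}$ converges weakly in $H^1$ to some $v\geq0$, $v\neq0$. The form $\int(|\nabla v|^2-\lambda_0v^2)$ is non-negative, hence weakly lower semicontinuous, so it vanishes at $v$. Thus $v$ is an $L^2$ ground state of $-\Delta$. On a connected manifold such a function is unique up to a factor. Hence $v$ is $G$-invariant, and therefore constant. This is impossible because $M$ has infinite volume. So $s(\kappa)\to+\infty$ as $\kappa\to0$.
\end{proof}

\subsection{Proof of the model lemma}\label{sec:model}
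We minimize $\F_\kappa$ among invariant log-concave densities. This class is preserved by taking powers, and we will see that it is preserved by the heat flow. These two variations are enough to force the minimizer to solve \eqref{eq:EL}.

\begin{definition}
Let $\mathcal C$ be the class of $K$-invariant functions $u:M\to[0,\infty)$, not almost everywhere zero, whose restriction to $\fa$ is log-concave.
\end{definition}

The origin is the barycenter of every $W$-orbit. Hence each $u\in\mathcal C$ is bounded by $u(o)$.

In $\R^n$ the next lemma is due to H.~J.~Brascamp and E.~H.~Lieb \cite{BL}. For rotationally symmetric spaces, see K.~Ishige, P.~Salani and A.~Takatsu \cite{IST}. We use the envelope method of O.~Alvarez, J.-M.~Lasry and P.-L.~Lions \cite{ALL}.

\begin{lemma}\label{lem:heat}
If $u_0\in\mathcal C$, then $e^{t\Delta}u_0\in\mathcal C$ for all $t>0$.
\end{lemma}
\begin{proof}
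Let $\Omega\subset\fa$ be the interior of $\{u_0>0\}$. The functions
\[
u_0\cdot\min\bigl\{1,\ j\operatorname{dist}\bigl(\cdot,\fa\setminus(\Omega\cap\{|x|<j\})\bigr)\bigr\}
\]
belong to $\mathcal C$ and increase to $u_0$ almost everywhere. So we may assume that $u_0$ is continuous with compact support. Fix $T>0$. The function $u(t,\cdot):=e^{t\Delta}u_0$ is continuous on $[0,T]\times\fa$, smooth and positive for $t>0$, and uniformly $O(e^{-\beta|x|})$ for every $\beta$. Its log-concave envelope is
\[
\tilde u(t,z):=\inf_{p\in\fa}\ \max_{x\in\fa}\ u(t,x)e^{\langle p,z-x\rangle}.
\]
This function is upper semicontinuous, is $O(e^{-|z|})$, satisfies $\tilde u\geq u$, and equals $u$ at $t=0$. Suppose that $\tilde u\neq u$. Then $e^{-t}(\tilde u-u)$ has a positive maximum at a point $(t_0,z)$ with $t_0>0$. We omit $t_0$ from the notation.

Since $-\log u$ grows superlinearly, its convex envelope is attained by a finite convex combination. Thus there are points $x_i$ and weights $\theta_i>0$ with sum $1$, and an affine function $\ell\geq\log\tilde u$, such that
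\[
z=\sum_i\theta_ix_i,\qquad\ell(x_i)=\log u(x_i),\qquad\ell(z)=\log\tilde u(z).
\]
Let $p:=D\ell$, so that $Du(x_i)=u(x_i)p$, and let $c_i:=\theta_i\tilde u(z)/u(x_i)$. The function
\[
(t,h)\longmapsto e^{-t}\Bigl(\prod_iu(t,x_i+h)^{\theta_i}-u(t,z+h)\Bigr)
\]
is at most $e^{-t}(\tilde u-u)(t,z+h)$, with equality at $(t_0,0)$. So it has a maximum there, and
\begin{equation}\label{eq:max}
\sum_ic_i\,\partial_tu(x_i)>\partial_tu(z),\qquad Du(z)=\tilde u(z)p,\qquad\sum_ic_i\,D^2u(x_i)\leq D^2u(z).
\end{equation}
We claim that, for every root $\alpha$,
\begin{equation}\label{eq:claim}
\sum_ic_i\,\Gamma_\alpha u(x_i)\leq\Gamma_\alpha u(z).
\end{equation}
By \eqref{eq:laplacian} and the heat equation, this contradicts \eqref{eq:max} and proves the lemma.

From $\ell(s_\alpha x_i)\geq\log u(s_\alpha x_i)=\ell(x_i)$ we get $\alpha(p)\alpha(x_i)\leq0$. Since $\Gamma_{-\alpha}=\Gamma_\alpha$, we may assume that $\alpha(p)\leq0$. There are three cases.

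\emph{Case 1: $\alpha(p)<0$.} Since $\alpha(Du)$ vanishes on the wall, no $x_i$ lies on it. Hence $\alpha(x_i)>0$ for all $i$. By the convexity of $\coth$ on $(0,\infty)$,
\[
\sum_ic_i\,\Gamma_\alpha u(x_i)=\tilde u(z)\alpha(p)\sum_i\theta_i\coth\alpha(x_i)\leq\tilde u(z)\alpha(p)\coth\alpha(z)=\Gamma_\alpha u(z).
\]

\emph{Case 2: $\alpha(p)=0$, and $\alpha(x_i)=0$ for all $i$.} Then $\alpha(z)=0$, and \eqref{eq:claim} is contained in the last inequality of \eqref{eq:max}.

\emph{Case 3: $\alpha(p)=0$, and $\alpha(x_j)\neq0$ for some $j$.} Now $\ell$ is constant on lines parallel to $\alpha$. Thus $x_i$ is a maximum of $u$ on $x_i+\R\alpha$, and $\Gamma_\alpha u(x_i)\leq0$ for every $i$. The set $\{\log\tilde u=\ell\}$ is convex, and contains $s_\alpha x_j$ and all the $x_i$. So it contains the segment from $z$ to $z+\theta_j(s_\alpha x_j-x_j)$, which is non-trivial and parallel to $\alpha$. On this segment $\tilde u$ is constant, and therefore $u\geq u(z)$ by the choice of $z$. Since $\alpha(Du(z))=0$, this gives $D^2u(z)(\alpha,\alpha)\geq0$. Hence $\Gamma_\alpha u(z)\geq0$, whether or not $z$ lies on the wall.
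\end{proof}

\begin{proposition}\label{prop:existence}
If $M$ is irreducible, then $\mathcal C$ contains a solution.
\end{proposition}
\begin{proof}
Let $\lambda$ be the infimum of $\F_\kappa(u^2)$ among all $u\in\mathcal C\cap H^1(M)$ with $\int u^2=1$. We first show that it is attained. As $W$ acts irreducibly on $\fa$, there is $c>0$ such that the convex hull of every orbit $Wx$ contains the centered ball of radius $c|x|$. By log-concavity, every competitor satisfies
\[
u(x)^2\,\vol\bigl(B(o,c|x|)\bigr)\leq1.
\]
So a minimizing sequence $u_j$ tends to zero at infinity, uniformly in $j$. Since $L(u_j^2)$ is bounded, the densities $u_j^2$ are tight. By Rellich's theorem, a subsequence converges weakly in $H^1$, strongly in $L^2$ and $L^{2+2/n}_{\rm loc}$, and almost everywhere. The limit $u$ has a representative in $\mathcal C$, namely $\liminf u_j$. The positive part of $u_j^2\log u_j^2$ converges in $L^1$, and Fatou's lemma applies to the negative part. Hence $u$ attains the infimum. By homogeneity,
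\begin{equation}\label{eq:restricted}
\int|\nabla v|^2-\kappa\int v^2\log v^2+\kappa\mu\log\mu-\lambda\mu\geq0,\qquad\mu=\int v^2,
\end{equation}
for all $v\in\mathcal C\cap H^1(M)$, with equality for $v=u$. Set
\[
a:=\int|\nabla u|^2,\quad b:=\int u^2\log u^2,\quad a':=\int|\nabla u|^2(2+\log u^2),\quad b':=\int u^2(\log u^2)^2.
\]
Then $\lambda=a-\kappa b$. Since $u$ is bounded, $a'<\infty$, but a priori we could have $a'=-\infty$ or $b'=+\infty$.

Take first $v=u^{1+t}$ in \eqref{eq:restricted}, divide by $t$ and let $t\downarrow0$. The quotient $(u^{2t}-1)/t$ decreases to $\log u^2$. By monotone convergence and Fatou's lemma, $0\leq a'-\kappa(b+b')+(\kappa-\lambda)b$. Thus $a'$ and $b'$ are finite, and
\begin{equation}\label{eq:power}
\kappa b'+\lambda b-a'\leq0.
\end{equation}

Take next $v=u_t:=e^{t\Delta}u$, which is allowed by Lemma \ref{lem:heat}. By the spectral theorem, the right derivatives at $t=0$ of $\int u_t^2$ and $\int|\nabla u_t|^2$ are $-2a$ and $-2\|\Delta u\|_{L^2}^2\in[-\infty,0]$. For the entropy, let $\Phi(y):=-y^2\log y^2$, so that $\Phi''(y)=-2\log y^2-6$. Define $\Phi_k$ by $\Phi_k(0)=\Phi_k'(0)=0$ and $\Phi_k''=\min\{\Phi'',k\}$. The function $\Phi-\Phi_k$ is convex and non-negative, so by Jensen's inequality $\int(\Phi-\Phi_k)(u_t)\leq\int(\Phi-\Phi_k)(u)$. Since $\Phi_k''$ is bounded on $[0,u(o)]$, it follows that
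\[
\limsup_{t\downarrow0}\frac1t\int\bigl(\Phi(u_t)-\Phi(u)\bigr)\leq-\int\Phi_k''(u)|\nabla u|^2.
\]
As $k\to\infty$, the right-hand side tends to $2a'+2a$. So \eqref{eq:restricted} gives
\[
0\leq-2\|\Delta u\|_{L^2}^2+2\kappa(a'+a)-2(\kappa-\lambda)a.
\]
Thus $\Delta u\in L^2$, and
\begin{equation}\label{eq:flow}
\|\Delta u\|_{L^2}^2-\kappa a'-\lambda a\leq0.
\end{equation}

Pairing $\Delta u$ with $u\max\{\log u^2,-k\}\in H^1(M)$ and letting $k\to\infty$, we get $\int\Delta u\cdot u\log u^2=-a'$. Expanding the square, we find
\begin{align*}
\|\Delta u+\kappa u\log u^2+\lambda u\|_{L^2}^2
&=\bigl(\|\Delta u\|_{L^2}^2-\kappa a'-\lambda a\bigr)\\
&\quad+\kappa\bigl(\kappa b'+\lambda b-a'\bigr)+\lambda\bigl(\lambda-a+\kappa b\bigr).
\end{align*}
The last term vanishes, and the other two are non-positive by \eqref{eq:flow} and \eqref{eq:power}. Hence $u$ solves \eqref{eq:EL}.
\end{proof}

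\begin{proof}[Proof of Lemma \ref{lem:model}]
The space $M$ is a Riemannian product of irreducible ones, and the product of the models of the factors has all the required properties. So let $M$ be irreducible, and let $U$ be given by Proposition \ref{prop:existence}. By Lemmas \ref{lem:regularity} and \ref{lem:invariant}, $\psi:=\log U$ is smooth and concave on $M$. Its maximum is at $o$.

Since $K$ acts irreducibly on $\fp$, the form $\nabla^2\psi(o)$ is a multiple of the metric. Suppose that it vanishes. Then $w_0:=\psi(o)-\psi\geq0$ satisfies $\Delta w_0-|\nabla w_0|^2=-2\kappa w_0\leq0$ by \eqref{eq:log}, and vanishes at $o$. By the strong maximum principle $U$ is constant, which is impossible. So $\nabla^2\psi(o)$ is negative definite.

It remains to bound the growth. The convex function $w:=w_0+4$ satisfies
\[
\Delta w=|\nabla w|^2-2\kappa w+C_0
\]
for a constant $C_0$. Fix $p\in M$, and let $\eta$ be a cut-off function equal to $1$ on $B(p,2)$ and supported in $B(p,3)$. Multiplying by $\eta^2/w$, integrating by parts and using $w\geq4$, we get
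\[
\int\eta^2\frac{|\nabla w|^2}{w}\leq\int\eta^2\frac{|\nabla w|^2}{w^2}+2\int\eta|\nabla\eta|\frac{|\nabla w|}{w}+C\leq\frac12\int\eta^2\frac{|\nabla w|^2}{w}+C,
\]
with $C$ independent of $p$. Hence $\int_{B(p,2)}|\nabla\sqrt w|^2\leq C$. The Poincar\'e inequality along a chain of balls from $o$ to $p$ gives $\int_{B(p,1)}w\leq C(1+r(p))^2$. By convexity and the geodesic symmetry at $p$, the value $w(p)$ is at most the average of $w$ over $B(p,1)$. So $w\leq C(1+r)^2$. Convexity also gives $|\nabla w(p)|\leq\sup_{B(p,1)}w$ and $|\nabla^2w|\leq\Delta w\leq|\nabla w|^2+C_0$, which completes the proof.
\end{proof}

\section{Isoperimetric sets in $M\times H_\C^m$}\label{sec:sets}
Isoperimetric sets in a homogeneous manifold exist for every volume and are bounded, see \cite{Ritore}. We follow \cite{Maggi} for sets of finite perimeter. It is classical that logarithmic Sobolev inequalities arise as limits in high dimension, see for instance \cite{BP}. Here the limit is taken after slicing.

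A ball of radius $\varrho$ in $H_\C^m$ has volume $(\pi^m/m!)\sinh^{2m}\varrho$, and its perimeter is $2m\coth\varrho$ times its volume. We use the following result \cite[Theorem 1.2]{Kalaj}: a set of finite volume in $H_\C^m$ has at least the perimeter of a ball with the same volume. This is the only place where the Gromov--Ros conjecture enters.

\begin{proof}[Proof of Theorem \ref{thm:sets}]
Write $V_m:=V(E_m)$. By Stirling's formula, $\kappa_m\to\kappa$. A ball of volume $V_mt$ in $H_\C^m$ has $\sinh^2\varrho=(m/\kappa_m)t^{1/m}$. So its perimeter is $V_mt\,\Theta(\log t)$, where
\[
\Theta(\sigma):=\sqrt{4m^2+4m\kappa_me^{-\sigma/m}}.
\]
Set
\[
A:=\Theta(0),\qquad N_m:=\frac A2\Bigl(\frac{P(E_m)}{V_m}-A\Bigr).
\]
We check the hypotheses of Lemma \ref{lem:compactness} for $f_{E_m}$ and $N_m$.

For $\delta>0$ small, let $f$ be the probability density proportional to $(U-\delta)_+^2$. Let $E$ be the set whose slices $E_x$ are concentric balls of volume $V_mf(x)$. It is $K\times U(m)$-invariant and has volume $V_m$. Using $\sqrt{A^2+t}\leq A+t/(2A)$, we get
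\[
\frac{P(E)}{V_m}=\int\sqrt{f^2\Theta(\log f)^2+|\nabla f|^2}\leq A+\frac2A\Bigl(\frac14I(f)+\kappa_m\int m\bigl(f^{1-1/m}-f\bigr)\Bigr).
\]
The bracket tends to $\F_\kappa(f)$ as $m\to\infty$, because $f$ is bounded with compact support. By the decay of $U$, we have $\F_\kappa(f)\to\Lambda(\kappa)$ as $\delta\to0$. Since $P(E_m)\leq P(E)$, it follows that $\limsup N_m\leq\Lambda(\kappa)$.

Now let $f:=f_{E_m}$. Let $Z$ be a smooth, compactly supported vector field on $M$ with $|Z|\leq\beta<A$, and put $\gamma:=\sqrt{1-|Z|^2/A^2}$. Split the outer normal of $E_m$ as $\nu=\nu_1+\nu_2$, with $\nu_1$ tangent to $M$ and $\nu_2$ tangent to $H_\C^m$. By the Cauchy--Schwarz inequality,
\[
1\geq\gamma|\nu_2|+A^{-1}\langle Z,\nu_1\rangle.
\]
We integrate over $\partial^*E_m$, using the coarea formula for the first term and the divergence theorem for the second. The isoperimetric inequality in each slice then gives
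\[
\frac{P(E_m)}{V_m}\geq\int f\Bigl(\gamma\,\Theta(\log f)+\frac1A\dv Z\Bigr).
\]
In particular $\TV(f)$ is finite. So is $L(f)$, because $E_m$ is bounded. The function $\Theta$ is convex with $\Theta'(0)=-2\kappa_m/A$, so $\Theta(\sigma)\geq A-2\kappa_m\sigma/A$. Therefore
\[
N_m\geq\int f\Bigl(\frac12\dv Z-\frac{A^2}2(1-\gamma)-\kappa_m\gamma\log f\Bigr).
\]
For fixed $\beta$ and $m\to\infty$, we have $\frac{A^2}2(1-\gamma)=\frac14|Z|^2+o(1)$ and $\kappa_m\gamma=\kappa+o(1)$, uniformly in $Z$. This is \eqref{eq:almost}.

By Lemma \ref{lem:compactness}, $N_m\to\Lambda(\kappa)$. Squaring $P(E_m)/V_m=A+2N_m/A$ gives the stated expansion. The invariant sets constructed above attain it when $\delta\to0$ slowly enough. Finally, by Lemma \ref{lem:compactness} and Theorem \ref{thm:stable}, every subsequence has a further subsequence along which $\inf_{g\in G}\|f_{E_m}\circ g-f_\kappa\|_{L^1}\to0$. Hence the whole sequence has this property.
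\end{proof}

\end{document}
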